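# Universality of front speeds in periodic domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an ignition nonlinearity, or a monostable one with $f'(0)=0$, and let $N\ge2$. We prove that, up to a constant factor, every positive continuous function on $\mathbb S^{N-1}$ is a uniform limit of critical front speeds of $u_t=\Delta u+f(u)$ in smooth periodic domains. The condition $f'(0)=0$ is necessary. Consequently, invasion shapes approximate every convex body containing the origin in its interior, up to dilation, and they can have corners. The same holds in $\mathbb R^N$ with a periodic scalar conductivity. We also prove the uniform-density form of a conjecture of Ding and Giletti on bistable speeds.

## 1. Introduction

Let $N\ge 2$. We study

$$u_t=\Delta u+f(u)\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega,\tag{1}$$

in a smooth connected periodic domain $\Omega$, and

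$$u_t=\operatorname{div}(a(x)\nabla u)+f(u)\ \text{ in }\mathbb R^N,\tag{2}$$

with a smooth periodic scalar $a>0$. Except in the bistable case, we assume:

**(H)** $f\in C^{1,\alpha}([0,1])$ is nonincreasing near $1$. For some $\theta\in[0,1)$, $f=0$ on $[0,\theta]\cup\{1\}$ and $f>0$ on $(\theta,1)$.

This covers the ignition case $\theta>0$ and the monostable case $\theta=0$.

A pulsating front with direction $e\in\mathbb S^{N-1}$ and speed $c$ is a solution $\Phi(x\cdot e-ct,x)$, where $\Phi$ is periodic in its second variable, $\Phi(-\infty,\cdot)=1$ and $\Phi(+\infty,\cdot)=0$. Berestycki and Hamel [BH] proved that there is a least such speed $c^*(e)>0$. A solution with compactly supported initial datum is *invading* if it tends to $1$ locally uniformly. Such solutions spread like $t\mathcal W$, where

$$\mathcal W=\{x:\ x\cdot e\le c^*(e)\ \text{ for all }e\in\mathbb S^{N-1}\}.\tag{3}$$

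This is the Freidlin–Gärtner formula [FG, W, R], proved for (1) by Ducasse [D]. The radial function $w$ of $\mathcal W$ is the invasion speed.

Which functions $c^*$ and which shapes $\mathcal W$ occur? Ducasse raises this question and asks whether $w$ is regular.

### Previous results

* For KPP nonlinearities, $c^*$ is given by an eigenvalue formula [BHN]. It is even and is the support function of $\mathcal W$.
* For monostable and ignition $f$, Ducasse [D] constructed domains in which $c^*$ is not constant and $c^*\not\equiv w$.
* The strongest realization result I know is due to Ding and Giletti [DG]. They prescribe speeds of one sign in *finitely many rational directions*, using a specially designed *bistable* reaction $f(x,u)$. They conjecture that any continuous speed function may be admissible.
* Giletti and Rossi [GR2] showed that bistable invasion shapes can have corners. Absence of corners, or the weaker property that $c^*$ is the support function of $\mathcal W$, is a hypothesis in results of Lin and Zlatoš [LZ] and of Guo, Hamel and Rossi [GHR2]. I know of no earlier ignition or monostable example in which it fails.

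### New results

We control all directions simultaneously. The reaction is given in advance and does not depend on $x$.

**Theorem 1.** *Let $f$ satisfy (H) and $f'(0)=0$. Let $c:\mathbb S^{N-1}\to(0,\infty)$ be continuous and let $\varepsilon>0$.*

*(a) There are a smooth connected $\mathbb Z^N$-periodic domain $\Omega$ and $\lambda>0$ such that the critical speed of (1) satisfies $|\lambda^{-1}c^*(e)-c(e)|<\varepsilon$ for all $e$.*

*(b) There is a smooth periodic $a>0$, of some period, such that the critical speed of (2) satisfies $|c^*(e)-c(e)|<\varepsilon$ for all $e$.*

*If instead $f'(0)>0$, then $c^*(e)\le C_f\,c^*(-e)$ for all $\Omega$, $a$ and $e$, so both statements fail.*

**Theorem 2.** *Let $c\in C(\mathbb S^{N-1})$ be nonnegative or nonpositive, and let $\varepsilon>0$. There are a smooth $\mathbb Z^N$-periodic $a>0$ and a smooth bistable $f=f(u)$ with the following properties. The only $\mathbb Z^N$-periodic steady states of (2) with values in $[0,1]$ are $0$ and $1$, which are linearly stable, and $1/2$, which is linearly unstable. The front speeds satisfy $|c^*(e)-c(e)|<\varepsilon$ for all $e$.*

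Bistable speeds cannot take opposite signs (see [DG]). Thus Theorem 2 identifies the uniform closure of the admissible set of Ding and Giletti. Exact realization of every continuous function should not be expected, since nonvanishing speeds are differentiable in $e$ under the assumptions of [G].

**Corollary 3.** *Let $f$ satisfy (H) and $f'(0)=0$. Let $\mathcal K$ be a convex body with $0$ in its interior, and let $\varepsilon>0$. There are $\Omega$ and $\lambda$ as in Theorem 1(a) such that:*

1. *$\lambda^{-1}\mathcal W$ is within Hausdorff distance $\varepsilon$ of $\mathcal K$.*
2. *$c^*(e)>\varepsilon^{-1}\max w$ outside a set of directions of measure less than $\varepsilon$.*
3. *$\partial\mathcal W$ has a point with more than one outer normal, so $w$ is not differentiable.*
4. *Every invading solution has a large-time limit profile, along lattice translations, that is neither constant nor a time slice of a pulsating front.*

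Item 4 complements [GHR1], where fronts are shown to appear among the limit profiles of ignition and bistable equations in $\mathbb R^N$. We do not address exact realization, such as Ducasse's question whether $c^*$ can be exactly constant when $\Omega\ne\mathbb R^N$.

### Method

We build a periodic circuit of AND gates, OR gates and delays whose signal speed is close to $c$ (§3). In the plane, this must be done without crossing wires. We simulate the circuit by a network of ODEs with symmetric diffusive coupling (§4), and realize the network by chambers joined by thin tubes (§5).

Several ingredients have precedents: max–min representations of Hamiltonians [ES], threshold growth models [GG], geometric logic gates in excitable media [TS], one-way propagation caused by geometry [DR], and the reduction of dumbbell domains to ODEs [HV]. No result of these five papers is used.

## 2. Preliminaries

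Nonlinearities are extended by $0$ outside $[0,1]$, and $L$ is a Lipschitz constant of $f$. Sub- and supersolutions are bounded, locally Lipschitz and understood in the weak sense. The comparison principle holds for them. A function that is locally a minimum of finitely many supersolutions is a supersolution, and similarly for maxima of subsolutions.

We use the following published facts.

**(F1)** [BH] Under (H), fronts with speed $c^*(e)$ exist. For ignition $f$ the speed is unique and the front satisfies $v_t>0$. For monostable $f$, $c^*(e)$ is the limit of the speeds of ignition truncations $\tilde f\le f$. This includes travelling waves on the line.

**(F2)** [D] For an invading solution of (1) and a closed set $C$ disjoint from $\mathcal W$, we have $\sup_{tC\cap\overline\Omega}u(t,\cdot)\to0$ as $t\to\infty$.

**(F3)** [BHN] For KPP $f$, $c^*(e)=\min_{s>0}(k(se)+f'(0))/s$. Here $k(p)$ is the eigenvalue in $\operatorname{div}(a\nabla\varphi)=k(p)\varphi$, $\partial_\nu\varphi=0$, with $\varphi>0$ and $e^{p\cdot x}\varphi$ periodic.

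**(F4)** [GR1]; see also [DG]. If the periodic steady states of (2) are as in Theorem 2, then every direction has a front, with speed $c^*(e)\in\mathbb R$. If $c^*(e)=0$, this means a stationary solution with the same limits. If $c^*(e)>0$, the front satisfies $v_t>0$.

**Lemma 4.** *In the setting of (F1) or (F4), let $p\neq0$ and $e=p/|p|$.*

*(i) Suppose a subsolution $\underline u$ satisfies $\sup\underline u<1$ and vanishes for $t-p\cdot x\le-B$. Suppose also that $\underline u\ge1/4$ for $t-p\cdot x\ge B$ and $x$ in some lattice orbit. Then $c^*(e)\ge1/|p|$.*

*(ii) Suppose a supersolution $\overline u\ge0$ tends uniformly to $1$ as $t-p\cdot x\to+\infty$ and to $0$ as $t-p\cdot x\to-\infty$. Then $c^*(e)\le1/|p|$.*

*Proof.* (i) A lattice translate of the critical front lies above $\underline u$ at $t=0$, hence for all $t\ge0$. This gives the bound.

(ii) By (F1), we may assume that $f$ is ignition or bistable. We may also assume $c^*(e)>0$. Let $v$ be the front, and fix $\epsilon\in(0,1)$. Substituting $v((1-\epsilon)t,x)-\delta$ into the equation leaves the residual

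$$-\epsilon v_t+f(v)-f(v-\delta).$$

This is negative for small $\delta>0$. Indeed, $f$ is nonincreasing near $0$ and $1$, and elsewhere $v_t$ has a positive lower bound by periodicity. A time shift of this subsolution lies below $\overline u$ at $t=0$. Hence $(1-\epsilon)c^*(e)\le1/|p|$. ∎

In particular, (ii) shows that $c^*$ is nondecreasing in $f$.

## 3. Circuits with a prescribed speed

A *periodic graph* is a connected $\mathbb Z^N$-invariant graph with finitely many orbits of vertices and edges, drawn in $\mathbb R^N$ with polygonal edges and **without crossings**. All data attached to it are periodic.

A *circuit* is a directed periodic graph. Its edges, called wires, have delays $d\ge0$. Its vertices $g$, at positions $x_g$, are min-gates or max-gates. Every gate has an incoming and an outgoing wire. A max-gate has exactly two incoming wires and one outgoing wire.

Given times $T=(T_g)$, let $F_g(T)$ be the minimum or maximum, according to the type of $g$, of $T_h+d$ over the wires $h\to g$. We call $T$ a *schedule of slope $p$* if $T_{g+k}=T_g+p\cdot k$ for $k\in\mathbb Z^N$. A family of schedules is *bounded* if $p$ and $T_g-p\cdot x_g$ are uniformly bounded.

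**Proposition 5.** *Let $c>0$ be continuous and $0<\varepsilon<\frac12\min c$. There are a circuit, $\sigma>0$, and a bounded family of schedules $T^{\pm}=T^{\pm}(e)$, $e\in\mathbb S^{N-1}$, of slopes $e/c^\pm(e)$, such that*

$$|c^\pm(e)-c(e)|<\varepsilon,\qquad T^+\le F(T^+),\qquad T^-\ge F(T^-)+\sigma .$$

We will describe some gates by finite min–max expressions, computed through acyclic sets of auxiliary gates. It suffices to check the inequalities for these expressions. The auxiliary times are then defined successively by $T^+=F(T^+)$ and $T^-=F(T^-)+\sigma'$, with $\sigma'$ small.

### Proof for $N\ge3$

For each $e$, take an orthonormal basis $(b_l)$ of $e^\perp$ and set

$$H_e(p)=\min_{l,\pm}\,(c(e)e\pm Mb_l)\cdot p=c(e)\,e\cdot p-M\max_l|b_l\cdot p|.$$

Then $H_e(e)=c(e)$. For large $M$, we have $H_e\le c+\varepsilon/2$ on the sphere, because $H_e\le0$ away from $e$. Take the maximum of finitely many $H_e$ and perturb the coefficients to be rational. This gives

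$$H(p)=d^{-1}\max_i\min_j k_{ij}\cdot p,\qquad k_{ij}\in\mathbb Z^N,\quad d>0,$$

with $|H-c|<\varepsilon$ on the sphere.

At each $x\in\mathbb Z^N$, place a gate computing

$$\min\Big\{d+\min_i\max_jT_{x-k_{ij}},\ \ d'+\min_{k\in\mathbb Z^N,\,|k|=1}T_{x-k}\Big\},\qquad d'=\frac2{\min c}.$$

For $T_x=p\cdot x$, this equals $T_x+\min\{d(1-H(p)),\,d'-|p|_\infty\}$. Take $p=e/H(e)$ for $T^+$, and a slightly larger fixed multiple of it for $T^-$. The graph is connected, and it can be drawn periodically without crossings by general position. ∎

### Proof for $N=2$

Choose nonzero $n_1,\dots,n_{2m}\in\mathbb Z^2$, $m\ge2$, with distinct directions, numbered counterclockwise modulo $2m$, such that $n_{j+m}=-n_j$. Choose $\rho_j>0$ so that $\rho_jn_j$ lies on the curve $\{e/c(e)\}$. Let $\Pi$ be the closed polygonal curve with these vertices.

If the directions are dense enough, then $\big||p|^{-1}-c(p/|p|)\big|<\varepsilon$ in a neighbourhood of $\Pi$. It suffices to find schedules of both kinds, in every direction, with slopes in this neighbourhood.

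**The circuit.** Let $\ell_j(x)=n_j\cdot x+b_j$, with $b_{j+m}=-b_j$. Choose the $b_j$ so that no three of the lines $\{\ell_j=k\}$, $k\in\mathbb Z$, are concurrent. The intersection points, which we call *junctions*, cut the lines into open *segments*.

At a junction $x$, the set $I(x)=\{i:\ell_i(x)\in\mathbb Z\}$ has four elements. For $i\in I(x)$, let $E_i=E_i(x)$ be the unique segment issuing from $x$ on which $\ell_i<\ell_i(x)$. Two segments $E_i,E_{i'}$ bound one of the four sectors at $x$ exactly when $i'\ne i,i+m$.

At the midpoint of each segment $E$, with endpoints $x,y$, place a gate computing $\min(T_x,T_y)$. At each junction $x$, place a gate computing the minimum of the following quantities:

* **(A)** $T_{E_i}+\rho_i$, for each $i\in I(x)$;
* **(B)** $\max(T_{E_i},T_{E_{i'}})$, for each sector with nonconsecutive indices $i,i'$;
* **(C)** $\min_{0\le r\le R}\max(X_r,Y_r)$, for each sector with indices $i,i+1$, where
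$$X_r=T_{E_i}+\tfrac rR\rho_i,\qquad Y_r=T_{E_{i+1}}+(1-\tfrac rR)\rho_{i+1}.$$

Here $R$ is a large integer and $r$ ranges over integers.

This circuit can be drawn without crossings. The two wires between $x$ and $E_i$ run side by side along the segment. Each sector contains the triangle spanned by $x$ and the two adjacent midpoints, and all these triangles have disjoint interiors. We draw (B) or (C) inside that triangle. Since $Y_r$ decreases with $r$, (C) is the last term of the recursion

$$Z_0=\max(X_0,Y_0),\qquad Z_r=\max\big(Y_r,\min(X_r,Z_{r-1})\big).$$

This is a path of gates ending at $x$, fed from one side by $E_i$ and from the other by $E_{i+1}$. It is planar.

**The schedules $T^+$.** For an index $j$ and $s\in[0,1]$, set

$$S=s\rho_j\lfloor\ell_j\rfloor+(1-s)\rho_{j+1}\lfloor\ell_{j+1}\rfloor .$$

This function is constant on each segment. Its slope runs through $\Pi$ as $j$ and $s$ vary. On moving from $x$ into $E_i(x)$, the number $\lfloor\ell_i\rfloor$ drops by one and every other $\lfloor\ell_{i'}\rfloor$ is unchanged. Hence

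$$\Delta_i:=S(x)-S(E_i)=\begin{cases}s\rho_j&i=j,\\(1-s)\rho_{j+1}&i=j+1,\\0&\text{otherwise.}\end{cases}$$

Take $T^+=S$. The inequality at the segment gates follows from $\Delta_i\ge0$. At a junction, we must check that each quantity (A)–(C) is at least $S(x)$.

For (A), use $\Delta_i\le\rho_i$. In a sector whose indices are not $j,j+1$, one of the two drops is zero, which suffices. In a sector with indices $j,j+1$, each $r$ satisfies $s\le r/R$ or $1-s\le1-r/R$. Thus $T^+\le F(T^+)$.

**The schedules $T^-$.** Consider the parameters

* (I) $s\in[0,1]$ and $q=n_j+n_{j+1}$;
* (II) $s=1$ and $q=n_j+s'n_{j\pm1}$, with $s'\in[0,1]$.

Set

$$T_x=(1+\tfrac1R)S(x)+\tfrac1R\,q\cdot x,\qquad T_E=\min(T_x,T_y)+\sigma .$$

As $j$ and the parameters vary, the slopes trace a closed curve within $O(1/R)$ of a parametrization of $\Pi$. For large $R$, this curve lies in the chosen neighbourhood and winds around $0$. It therefore meets every ray. Only the inequality at the junctions remains to be checked.

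Call a line of the arrangement *admissible* unless we are in case (II) and the line is orthogonal to $n_j$. No line has a normal strictly between two consecutive $n_i$. Therefore, along an admissible line, $q\cdot x$ is strictly monotone and $S$ is weakly monotone in the same direction.

Call $E_i(x)$ *descending* if it lies on an admissible line and its other endpoint $y$ satisfies $q\cdot(x-y)>0$. In that case $S(y)\le S(E_i)$, and $q\cdot(x-y)$ has a uniform positive lower bound by compactness. For small $\sigma$, every descending segment thus satisfies

$$T_x-T_{E_i}\ge(1+\tfrac1R)\Delta_i+\sigma.\tag{4}$$

In case (II) with $j\in I(x)$, the segment $E_j$ is descending. Then (A) and (4) give the required inequality.

In all other cases, both lines through $x$ are admissible. There are then two descending segments $E_i,E_{i'}$, and they bound a sector. If $i,i'$ are not consecutive, use (B) and (4).

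Suppose that $i'=i+1$. Along $E_i$, the function $\ell_{i+1}$ is constant and $\ell_i$ decreases, and conversely along $E_{i+1}$. Since both segments descend, $q$ lies in the open cone spanned by $n_i,n_{i+1}$. In case (II) this would force $j\in\{i,i+1\}\subset I(x)$, which has been excluded. So we are in case (I), with $i=j$. The integer $r=\min(R,\lfloor(R+1)s\rfloor)$ satisfies

$$r\le(R+1)s,\qquad R-r\le(R+1)(1-s).$$

Now (C) and (4) give the required inequality. ∎

### A normal form

We may assume that every gate $g$ has total degree at most three, with one or two inputs $g',g''$, and that

$$T^+_g\le d_g+\operatorname{op}_g(T^+_{g'},T^+_{g''}),\qquad T^-_g\ge d_g+\operatorname{op}_g(T^-_{g'},T^-_{g''}),\qquad d_g>0.\tag{5}$$

Here $\operatorname{op}_g$ is $\min$ or $\max$, and $g'=g''$ for a gate with one input.

To achieve this, replace each min-gate of degree $n$ by a small directed cycle of $n$ min-gates with zero delays, one for each incident wire. On each original wire $h\to g$, insert a one-input gate, and put the whole delay $d$ before that gate. Finally, add a small $\delta>0$ to every delay. No crossings are created.

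Max-gates keep their times. For $T^+$, give all gates of the cycle of $g$ the time $T_g^+$, and give the inserted gate the time $T_h^++d$. For $T^-$, give the inserted gate the time $T_h^-+d+\delta$. Give the gates of the cycle the successive times $T_g^--n\delta,\dots,T_g^--\delta$, starting at an incoming wire that attains $F_g(T^-)$. Then (5) holds provided $(n+2)\delta\le\sigma$ for all degrees $n$.

## 4. From circuits to diffusive networks

From now until §6, $f$ satisfies (H) and $f'(0)=0$.

A *network* is a periodic graph whose nodes $i$, at positions $x_i$, have masses $m_i>0$, and whose edges have conductances $\kappa_{ij}=\kappa_{ji}>0$. Set

$$\mathcal N_i[U]=\dot U_i-\sum_{j\sim i}\frac{\kappa_{ij}}{m_i}(U_j-U_i)-f(U_i).$$

An *upper barrier* of slope $p$, with constants $B,\mu>0$, is a family of Lipschitz functions $U_i:\mathbb R\to(0,1]$ such that:

* $B^{-1}\le U_i/\min(1,e^{\mu(t-p\cdot x_i)})\le B$ and $|\dot U_i|\le BU_i$;
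* $U_i=1$ for $t-p\cdot x_i\ge B$;
* $\mathcal N_i[U]\ge U_i/B$ a.e. on $\{U_i<1\}$.

A *lower barrier* of slope $p$ is a family of $B$-Lipschitz functions $V_i:\mathbb R\to[0,1]$ such that:

* $V_i=0$ for $t-p\cdot x_i\le-B$;
* $V_i\ge1/2$ for $t-p\cdot x_i\ge B$ and $i$ in some orbit;
* $\mathcal N_i[V]\le-1/B$ a.e. on $\{V_i>0\}$.

**Proposition 6.** *Given the circuit and schedules in (5), there are a network and $\Lambda>0$ with the following property. For every $e$, the network has an upper barrier of slope $\Lambda e/c^+(e)$ and a lower barrier of slope $(1+2\varepsilon)\Lambda e/c^-(e)$. The constants $B,\mu$ do not depend on $e$.*

We first construct an ideal system with one-way couplings and linear losses. We then obtain both features from symmetric couplings. The *residual* of an equation always means its left side minus its right side.

### Step 1. Delay lines

Let $c_0$ be the critical speed of $f$ on the line, and let $c_1=c_0/(1+\varepsilon)$. By (F1), some ignition $\tilde f\le f$ has a decreasing front $Q$ with speed $\tilde c>c_1$. As in Lemma 4, for small $\delta>0$ the function $q=Q-\delta$ satisfies

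$$q''+c_1q'+f(q)\ge(\tilde c-c_1)|Q'|+\tilde f(Q-\delta)-\tilde f(Q)>0 .$$

The middle expression has a positive limit at $-\infty$. Put $\beta=1-\delta$, with $\delta$ so small that $\beta>\max(\theta,3/4)$. Cut off $1-Q$ far to the left, and evaluate at $-c_1t$. We obtain $k>0$ and a nondecreasing $C^2$ function $\phi_0$, negative near $-\infty$ and equal to $\beta$ near $+\infty$, such that

$$\phi_0'-c_1^{-2}\phi_0''+k\phi_0-f(\phi_0)\le-k\quad\text{on }\{\phi_0\ge0\}.$$

Next, let $\Psi$ be the critical front in the time variable. It increases from $0$ to $1$ and solves $\Psi'=c_0^{-2}\Psi''+f(\Psi)$. Since $f'(0)=0$, we have $f'\le k/2$ on some interval $[0,2u_0]$. For $0<\eta\le\min(u_0,ku_0/L)$, considering the cases $\Psi\le u_0$ and $\Psi\geq u_0$ gives

$$f(\Psi)-f(\Psi+\eta)+k(\Psi+\eta)\ge k\eta/2 .$$

Fix such an $\eta$, small enough for Lemma 7 below. Cut off $\Psi$ far to the left and add $\eta$. We obtain a nondecreasing $C^2$ function $\psi_0$, equal to $\eta$ near $-\infty$ and larger than $1$ near $+\infty$, such that

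$$\psi_0'-c_0^{-2}\psi_0''+k\psi_0-f(\psi_0)\ge k\eta/4 .$$

Put $\phi=\max(\phi_0,0)$ and $\psi=\min(\psi_0,1)$. After translations, there is $C_0$ such that

$$\phi=0\text{ on }(-\infty,-C_0],\quad\phi=\beta\text{ on }[0,\infty),\qquad\psi=\eta\text{ on }(-\infty,0],\quad\psi=1\text{ on }[C_0,\infty).$$

For $\tau>0$ and $\rho>1$, let $b=(c_0\tau)^{-2}$, $\tau'=(1+\varepsilon)\tau$, and

$$\mathcal D_sv(t)=v'(t)-b\,[v(t+s)-v(t)]-b\rho\,[v(t-s)-v(t)]+kv(t)-f(v(t)).$$

The functions $\phi_0''$ and $\psi_0''$ are uniformly continuous, and the truncations act with the favourable sign. Choosing $\tau$ small, and then $\rho>1$ close to $1$, we get $\sigma>0$ such that

$$\mathcal D_{\tau'}\phi\le-\sigma\ \text{ on }\{\phi>0\},\qquad\mathcal D_\tau\psi\ge\sigma\ \text{ on }\{\psi<1\}.\tag{6}$$

### Step 2. Logic

Let $K=2L$ and $G=(\mathrm{id}-f/K)^{-1}$. This is an increasing Lipschitz homeomorphism of $[0,1]$ with $y\le G(y)\le2y$. It satisfies $G(y)=y$ on $[0,\theta]$, $G(y)>y$ on $(\theta,1)$, and $G'(0)=1$.

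A *module* with inputs $X,Y\in[0,1]$ is a recursion

$$y_0=X,\qquad y_l=G(I_l),\qquad I_l=\alpha_ly_{l-1}+\alpha_l'Y\qquad(1\le l\le r),\tag{7}$$

where $\alpha_l>0$, $\alpha'_l\ge0$, $\alpha_1'>0$ and $\alpha_l+\alpha_l'\le1$. Its output is $\Gamma(X,Y)=y_r$.

**Lemma 7.** *For every sufficiently small $\eta>0$, there are modules $\Gamma_{\max}$ and $\Gamma_{\min}$ such that*

$$\Gamma_{\max}(\beta,\beta)>\beta,\qquad\Gamma_{\min}(\beta,0)>\beta,\qquad\Gamma_{\min}(0,\beta)>\beta.\tag{8}$$

*Moreover,*

$$\Gamma(X,Y)\le\tfrac\eta2\max(X,Y)\tag{9}$$

*holds for $\Gamma_{\max}$ when at least one input is $\le\eta$, and for $\Gamma_{\min}$ when both inputs are $\le\eta$.*

*Proof.* Choose $\alpha<1$ with $G(\alpha\beta)>\beta$, and let $G_\alpha(y)=G(\alpha y)$. Since $G_\alpha'(0)<1$, this map has a smallest positive fixed point $\vartheta$, and $\theta<\vartheta<\beta$.

Choose $r_1$ so that the iterate $G^{r_1}(\vartheta)$ exceeds $\beta$, and put $\Theta=G^{r_1}\circ G_\alpha^{r_2}$. Then $\Theta(\vartheta)>\beta$. For each $y_*<\vartheta$, we have $\sup_{(0,y_*]}G_\alpha(y)/y<1$. Hence $\sup_{(0,y_*]}\Theta(y)/y\to0$ as $r_2\to\infty$.

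Set $\Gamma_{\max}=\Theta\big(\vartheta(X+Y)/(2\beta)\big)$. If one input is at most $\eta\le1/2$, the argument of $\Theta$ is at most $3\vartheta/(4\beta)<\vartheta$. So (8) and (9) hold for large $r_2$.

For $\Gamma_{\min}$, choose $r_0$ with $(1-\alpha^{r_0})\beta\ge\vartheta$. Apply $y_l=G(\alpha y_{l-1}+(1-\alpha)Y)$ for $l\le r_0$, and then apply $\Theta$. Both input pairs $(\beta,0)$ and $(0,\beta)$ give $y_{r_0}\ge\vartheta$, which proves (8). Also $y_{r_0}\le2^{r_0}\max(X,Y)$. So (9) holds if $2^{r_0}\eta<\vartheta$ and $r_2$ is large. ∎

Fix $\gamma>0$ so small that (8) persists when every $I_l$ in (7) is multiplied by $1-2\gamma$.

### Step 3. The ideal system

Let $\Lambda$ be large. Replace each gate $g$ by a *unit*. This is a path of nodes $y_1,\dots,y_r,z_1,\dots,z_n$, where the $y_l$ correspond to the module of the type of $g$ and

$$n=n_g=\lceil(\Lambda d_g+C_0)/\tau\rceil.$$

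The inputs $X,Y$ are the last nodes of the units $g',g''$. With $z_0=y_r$, the equations are

$$\dot y_l=K\big((1-\gamma)I_l-y_l\big)+f(y_l)=K\big((1-\gamma)I_l-G^{-1}(y_l)\big),\tag{10}$$

$$\dot z_l=b(z_{l-1}-z_l)+b\rho(z_{l+1}-z_l)-kz_l+f(z_l).\tag{11}$$

The term containing $\rho$ is omitted for $l=n$.

**Lower barrier.** Put $t_g=(1+2\varepsilon)\Lambda T_g^-$ and

$$z_l(t)=\phi(t-t_g+(n-l)\tau'),\qquad1\le l\le n.$$

Then $z_n=\beta$ for $t\ge t_g$. By (5), after the time $s_g=t_g-(1+2\varepsilon)\Lambda d_g$, the inputs of $g$ dominate one of the pairs in (8) for its type. For that pair, let $\underline y_l=G((1-2\gamma)\underline I_l)$ be the values of the modified recursion. All $\underline I_l$ are positive.

Keep every $y_l$ at $0$ until time $s_g$. Then raise them one after another, each from $0$ to $\underline y_l$ with slope $K\gamma\underline I_l/2$, and keep them constant afterwards. Where $y_l>0$, the residual of (10) is at most $-K\gamma\underline I_l/2$. Moreover, $y_r\ge\beta$ after time $s_g+C_1$, where $C_1$ does not depend on $\Lambda$.

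For large $\Lambda$, we have $t_g-n\tau'-C_0\ge s_g+C_1$. Hence $y_r\ge\phi(t-t_g+n\tau')$ at all times. By (6), the residual of (11) is at most $-\sigma$ where $z_l>0$. At $l=n$, the omission only helps, because $\phi$ is nondecreasing.

**Upper barrier.** Now put $t_g=\Lambda T_g^+$ and $\omega_g(t)=\min(1,e^{\mu(t-t_g)})$. Take $\mu>0$ so small, depending on $\Lambda$, that $e^{\mu n_g\tau}\le2$ and $e^{\mu|t_g-t_h|}\le2$ for adjacent gates $g,h$.

Let $\psi_\mu(t)=\psi(t)\min(1,e^{\mu t})$. For $t\le-\tau$, we have $\mathcal D_\tau\psi_\mu\ge(k/2-O(\mu))\psi_\mu$. On the rest of $\{\psi_\mu<1\}$, (6) gives $\mathcal D_\tau\psi_\mu\ge\sigma-O(\mu)$.

For $t\le t_g$, set

$$z_l(t)=\psi_\mu(t-t_g+(n-l)\tau),\qquad 1\le l\le n.$$

For $t>t_g$, use the *ramp*

$$U(t)=\min\{1,\,U(t_g)+M(t-t_g)\},\tag{12}$$

where $M$ will be chosen last. This defines the inputs of every module. Define the $y_l(t)$ by the static recursion (7) for $t\le t_g$, and by (12) afterwards.

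All these functions are nondecreasing. We have $\eta\omega_g\le z_l\le2\omega_g$ and $z_n\le\omega_g$. Also $z_n\le\eta$ for $t\le t_g$. It follows that every value in unit $g$ is comparable to $\omega_g$, with constants independent of $\Lambda,\mu,M$.

Let $t<t_g$. The residual of (10) is $\dot y_l+K\gamma I_l\ge K\gamma y_l/2$. For (11), we first claim that

$$y_r\le\psi_\mu(t-t_g+n\tau).$$

This is clear if the right side equals $1$. Otherwise, (5) gives $t<t_g-\Lambda d_g\le\operatorname{op}_g(t_{g'},t_{g''})$. Then (9) applies and yields $y_r\le\eta\omega_g$, which proves the claim.

The term omitted at $l=n$ is $O(\mu)z_n$. Consequently, for small $\mu$ and $t<t_g$, every node of unit $g$ with value $U<1$ has residual at least $\sigma'U$. The constant $\sigma'>0$ is independent of $\Lambda,\mu,M$.

### Step 4. Symmetric couplings

Give $y_l$ the mass $\delta^l$, where $\delta>0$ is a new small parameter, and give $z_l$ the mass $\rho^{l-n}$. The last node of every unit then has mass $1$.

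In (10) and (11), the node $y_l$ is driven by $y_{l-1}$ and $Y$ at rates $K(1-\gamma)\alpha_l$ and $K(1-\gamma)\alpha_l'$, and $z_l$ is driven by $z_{l-1}$ at rate $b$. For each such coupling with nonzero rate, take an edge whose conductance is that rate times the mass of the driven node.

These edges also produce reverse couplings. Between the $z_l$, they are exactly the terms $b\rho(z_{l+1}-z_l)$ in (11). The other reverse couplings are new, and their number per node is bounded independently of $\delta$ and $\Lambda$. Their rates are at most $K\delta$, except for the action of $z_1$ on $y_r$, which has rate $b\rho^{1-n}\delta^{-r}$.

Choose $\delta$ small, then $\Lambda$ large, and then $\mu$ as in Step 3. Since $\rho>1$, all new rates are as small as we wish. Neighbouring values of the upper barrier are uniformly comparable, so both barriers keep half of their margins.

The remaining linear terms in (10) and (11) are losses $-k_iU_i$ with $0<k_i\le\max(k,K)$. Replace each loss by an edge of conductance $k_im_i$ to a new pendant node $i^*$ of large mass $m^*$, called a *reservoir*.

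For the lower barrier, put $V_{i^*}=0$. This leaves all residuals unchanged. For the upper barrier, put $U_{i^*}=\eta^*\omega_g$ for $t\le t_g$, and use (12) afterwards. Choose $\eta^*$ so small that the margin at node $i$ survives and $f(u)\le\mu u/2$ on $[0,\eta^*]$. This uses $f'(0)=0$. For $t<t_g$ and large $m^*$,

$$\mathcal N_{i^*}[U]\ge\frac\mu2U_{i^*}-\frac{k_im_i}{m^*}U_i\ge\frac\mu4U_{i^*}.$$

Finally, take $M\ge1+\max f+\max_i\sum_j\kappa_{ij}/m_i$. Then $\mathcal N_i[U]\ge1$ on every ramp while $U_i<1$. The other barrier conditions follow directly from the formulas. All constants are uniform in $e$, because the family of schedules is bounded.

It remains to draw the network without crossings. Draw each unit and its reservoirs in a small ball around its gate. Since the gate has degree at most three, its incoming wires are consecutive in the cyclic order when $N=2$. Attach one of them to $y_1$. Replace the other by parallel copies ending at the required $y_l$, all on one side of the path. Let the outgoing wires leave from $z_n$. For a one-input gate, use the same wire for both purposes and merge the double edge. This proves Proposition 6. ∎

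## 5. From networks to partial differential equations

Fix the network of Proposition 6. We work with $u_t=D\Delta u+f(u)$ for large $D$. All estimates in this section are uniform in $e$.

### 5.1. The domain

Choose a short straight segment inside each edge $ij$, and let $\ell_{ij}$ be its length. Removing these segments leaves a tree around each node $i$. Thicken each tree to a smooth bounded connected *chamber* $C_i$. We do this periodically, so that the chambers have disjoint closures and each segment meets them only at its endpoints, orthogonally to flat faces.

Multiplying all masses and conductances by one small constant does not change $\mathcal N$. After doing so, we can arrange $|C_i|=m_i$ by starting with very thin chambers and inflating them. The chambers are now fixed.

Let $r=D^{-1/(N-1)}$. Around each segment, place a circular cylinder with cross-sectional measure $A_{ij}=\kappa_{ij}\ell_{ij}/D$. Its radius is a constant multiple of $r$. Round off each mouth by adding a fixed shape scaled by $r$. The result is a smooth connected periodic domain $\Omega_D$.

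Seen from $C_i$, let $s\in[0,1]$ be the normalized axial coordinate on each adjacent tube. Let $S_i'$ consist of $C_i$ and the parts $\{s<3/4\}$ of these tubes. Close the cut ends by caps of fixed shape scaled by $r$, obtaining a smooth bounded domain $S_i\supset S_i'$. The domains $r^{-1}S_i$ are uniformly smooth, and $|S_i\setminus C_i|\to0$ as $D\to\infty$.

**Lemma 8.** *Let $z$ be smooth on $\overline{S_i}$ with $\partial_\nu z=0$, and let $\mathcal E=\sqrt D\,\|\nabla z\|_{L^2(S_i)}$. Then*

$$\operatorname{osc}z\le C\big(\mathcal E+r\|\Delta z\|_\infty\big),$$

*where $C$ is independent of $D$.*

*Proof.* The local Neumann estimate at scale $r$ gives

$$|\nabla z(x)|\le Cr^{-N/2}\|\nabla z\|_{L^2(S_i\cap B_r(x))}+Cr\|\Delta z\|_\infty .$$

Integrate this along a shortest path in $\overline{S_i}$ between two given points. The path has bounded length. It spends length at most $Cr$ in any ball of radius $r$, because the intersection of that ball with $\overline{S_i}$ is covered by boundedly many sets of intrinsic diameter $O(r)$. By Cauchy–Schwarz and Fubini, the first term contributes at most $Cr^{(1-N)/2}\|\nabla z\|_{L^2}=C\mathcal E$. ∎

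**Lemma 9.** *There are smooth functions $\chi_i$ and $\zeta_{ij}$, $j\sim i$, on $\overline{S_i'}$ that satisfy the Neumann condition on $\partial\Omega_D$ and have the following properties, uniformly as $D\to\infty$:*

* *$\chi_i=o(1)$ and $-D\Delta\chi_i\ge\mathbf 1_{S_i'\setminus C_i}-o(1)$;*
* *$D\Delta\zeta_{ij}=\kappa_{ij}/m_i+o(1)$;*
* *$\zeta_{ij}=s+o(1)$ on the tube $ij$, and $\zeta_{ij}=o(1)$ elsewhere.*

*Proof.* Write $\langle\cdot\rangle_E$ for the mean over $E$. Take a smooth $0\le b\le1$ with $b=1$ on $S_i\setminus C_i$ and $\int b=o(1)$. Solve the Neumann problem $-D\Delta\chi_i=b-\langle b\rangle_{S_i}$ in $S_i$, with mean zero. Then $\mathcal E^2\le o(1)\operatorname{osc}\chi_i$. Lemma 8 gives $\chi_i=o(1)$.

For $\zeta_{ij}$, take a smooth convex function $\xi(s)$ with $\xi=0$ for $s\le\sqrt r$, $\xi'=1$ for $s\ge2\sqrt r$, and $\xi''\le C/\sqrt r$. Regard it as a function on the tube $ij$ and its cap, and extend it by zero to $S_i$. Then $\int D\Delta\xi=\kappa_{ij}$. So the Neumann problem

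$$D\Delta z=\kappa_{ij}/|S_i|-D\Delta\xi$$

has a solution with mean zero. Set $\zeta_{ij}=\xi+z$. It remains to show that $z=o(1)$.

Let $\bar z(s)$ be the mean of $z$ over the cross-section of the cylinder at $s$. Integration by parts gives

$$\mathcal E^2=\kappa_{ij}\int\xi''(s)\,\bar z(s)\,ds .$$

For $s\le2\sqrt r$, Cauchy–Schwarz along the cylinder gives

$$|\bar z(s)-\bar z(0)|\le(s\ell_{ij}/A_{ij})^{1/2}\|\nabla z\|_{L^2}\le Cr^{1/4}\mathcal E.$$

For some $q>2$, the trace map $H^1(C_i)\to L^q(\partial C_i)$ is bounded. With the Poincaré inequality in the fixed chamber, this gives

$$|\bar z(0)-\langle z\rangle_{C_i}|\le CA_{ij}^{-1/q}\|\nabla z\|_{L^2}\le CD^{1/q-1/2}\mathcal E .$$

Finally, $|\langle z\rangle_{C_i}|\le o(1)\operatorname{osc}z$, since $z$ has mean zero on $S_i$. Altogether, $\mathcal E^2\le o(1)(\mathcal E+\operatorname{osc}z)$. Lemma 8 gives $\operatorname{osc}z\le C(\mathcal E+\sqrt r)$. Hence $\mathcal E$ and $\operatorname{osc}z$ tend to zero. ∎

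### 5.2. Barriers in the domain

Let $U$ and $V$ be the network barriers. With new constants $\gamma$ (small) and $M$ (large), define on $S_i'$

$$\overline u_i=(1+\gamma)U_i+\sum_{j\sim i}\big[(1+\gamma)(U_j-U_i)+\gamma(U_i+U_j)\big]\zeta_{ij}+MU_i\chi_i,$$

$$\underline u_i=V_i-\gamma+\sum_{j\sim i}(V_j-V_i-\gamma)\zeta_{ij}-M\chi_i .$$

Write $\mathcal Pu=u_t-D\Delta u-f(u)$. For $j\sim i$, the quantities $U_j$, $\dot U_j$ and $\dot U_i$ are all $O(U_i)$. Lemma 9 therefore gives

$$\mathcal P\overline u_i\ge\mathcal N_i[U]-(C\gamma+o(1))U_i\quad\text{in }C_i,$$

$$\mathcal P\overline u_i\ge(M-C-o(1))U_i\quad\text{in }S_i'\setminus C_i,$$

where $C$ is independent of $\gamma,M,D$. Likewise, $\mathcal P\underline u_i\le\mathcal N_i[V]+C\gamma+o(1)$ in $C_i$, and $\mathcal P\underline u_i\le C-M+o(1)$ elsewhere.

In $C_i$, we have $\overline u_i=(1+\gamma+o(1))U_i$ and $\underline u_i=V_i-\gamma+o(1)$. Fix $\gamma$ small and $M$ large. There is then $\sigma>0$ such that, for all large $D$,

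$$\mathcal P\overline u_i\ge\sigma U_i\ \text{ where }\overline u_i<1+\tfrac\gamma2,\qquad\mathcal P\underline u_i\le-\sigma\ \text{ where }\underline u_i>-\tfrac\gamma2.\tag{13}$$

The sets $S_i'$ and $S_j'$ overlap in the part $1/4<s<3/4$ of the tube $ij$. There,

$$\overline u_i-\overline u_j=\big(\gamma(2s-1)+o(1)\big)(U_i+U_j),\qquad\underline u_i-\underline u_j=-\gamma(2s-1)+o(1).$$

So near the cut end $s=3/4$ of $S_i'$, we have $\overline u_i>\overline u_j$ and $\underline u_i<\underline u_j$. Define

$$\overline u=\min\{1,\min_i\overline u_i\},\qquad\underline u=\max\{0,\max_i\underline u_i\},$$

using at each point the functions defined there. Each local function is inactive near its cut ends. Hence $\overline u$ is a supersolution and $\underline u$ is a subsolution in $\Omega_D$.

They satisfy the hypotheses of Lemma 4. In particular, $\underline u\le1-\gamma/2$. We conclude that

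$$\frac{c^-(e)}{1+2\varepsilon}\le\Lambda\,c^*(e)\le c^+(e)\qquad\text{for all }e.\tag{14}$$

### 5.3. Barriers in the whole space

Fix such a $D$. We now fill the holes with a poor conductor.

Let $d$ be the signed distance to $\partial\Omega_D$, positive outside $\Omega_D$. Let $\pi$ be the nearest-point projection onto $\overline{\Omega_D}$, defined in a neighbourhood of that set. We will choose $\delta>0$ small, and then $h>0$ small.

Take $a=\mathsf a(d)$, where $\mathsf a$ is smooth and nonincreasing, $\mathsf a=D$ on $(-\infty,0]$, and $\mathsf a=\delta h$ on $[h^2,\infty)$. In the layer $0\le d\le h$, set

$$Y=4\delta\int_0^d\frac{1-s/(2h)}{\mathsf a(s)}\,ds .$$

In $\Omega_D$, let $Y$ be $\delta$ times a fixed smooth periodic function that equals $4d/D$ near the boundary. Then $Y$ is $C^1$. In the layer,

$$0\le Y\le4d/h,\qquad Y|_{d=h}\ge2(1-h),\qquad\operatorname{div}(a\nabla Y)=-2\delta/h+O(1).\tag{15}$$

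We also need a smooth bounded profile $Z(\tau)$, comparable to $\min(1,e^{\mu\tau})$, such that

$$|Z'|+|Z''|\le CZ,\qquad Z'-f(Z)\ge\tfrac\mu2Z\ \text{ where }Z<2,\qquad Z(t-p\cdot x)\ge3\overline u_i(t,x).$$

Here $p$ is the slope of $U$. To construct it, start from $\eta_0(e^{\mu\tau}+e^{2(L+\mu)\tau})$, where $f(u)\le\mu u/2$ on $[0,2\eta_0]$. Flatten this function monotonically above the level $6$, and translate it far to the left.

For $d<h$ and $\pi x\in\overline{S_i'}$, define

$$\hat u_i=\overline u_i(t,\pi x)+Z(t-p\cdot\pi x)\,Y(x),\qquad\check u_i=\underline u_i(t,\pi x)-Y(x).$$

These functions are $C^1$ in $x$ across $\partial\Omega_D$, by the Neumann condition and because $Y=0$ there. For small $\delta$, they satisfy (13) in $\Omega_D$, with $\sigma$ and $\gamma$ halved.

In the layer, the gradient of any function of $\pi x$ is orthogonal to $\nabla a$ and $\nabla Y$. By (15), the residual of $\hat u_i$ in (2) is therefore at least $(2\delta/h-C)Z(t-p\cdot\pi x)$. The residual of $\check u_i$ is at most $C-2\delta/h$. Here $C$ is independent of $h$, so both have the required strict sign for small $h$.

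Now set

$$\hat u=\min\{1,\ Z(t-p\cdot x),\ \min_i\hat u_i\},\qquad\check u=\max\{0,\max_i\check u_i\}.$$

The gluing between different indices is unchanged, because the added terms do not depend on $i$. Near $d=h$, (15) gives $\hat u_i>Z(t-p\cdot x)$ and $\check u_i<0$. For $d\le2h^2$, we have $\hat u_i<Z(t-p\cdot x)$. So $Z(t-p\cdot x)$ is active only where $a=\delta h$, and its residual there is at least $\mu Z/4$.

Thus $\hat u$ and $\check u$ satisfy the hypotheses of Lemma 4, and (14) holds for (2).

Moreover, the active nonconstant pieces have residuals at least $\sigma'\hat u$ and at most $-\sigma'$ respectively, for some $\sigma'>0$. This gives the following stability property.

**(S)** *There is $\delta_0>0$ such that $\hat u$ and $\check u$ remain a super- and a subsolution for every Lipschitz $\tilde f$ with $|\tilde f(u)-f(u)|\le\delta_0u(1-u)$ on $[0,1]$.*

## 6. Proofs of the main results

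### Proof of Theorem 1

Since $\varepsilon$ in Proposition 5 is arbitrary, (14) makes $\Lambda c^*$ as close to $c$ as we wish.

For (a), take $D=n^2$ with $n$ a large integer, and let $\Omega=n^{-1}\Omega_D$. This domain is $\mathbb Z^N$-periodic. The change of variables turns the equation into (1) and divides speeds by $n$. So we can take $\lambda=1/(n\Lambda)$.

For (b), replace $a(x)$ by $\Lambda^2a(x/\Lambda)$. This multiplies speeds by $\Lambda$.

Now suppose $f'(0)>0$. Choose KPP nonlinearities $f_0\le f\le f_1$ satisfying (H), with slopes $0<r_0\le r_1$ at zero. The eigenvalue $k$ in (F3) is even, because the problems for $p$ and $-p$ are adjoint. It is nonnegative: dividing the equation by $\varphi$ and integrating over a cell shows that $k(p)$ is the mean of $a|\nabla\log\varphi|^2$. By monotonicity of $c^*$ in $f$,

$$c^*(e)\le\min_{s>0}\frac{k(se)+r_1}{s}\le\frac{r_1}{r_0}\min_{s>0}\frac{k(-se)+r_0}{s}\le\frac{r_1}{r_0}\,c^*(-e).\qquad∎$$

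### Proof of Theorem 2

The substitution $u\mapsto1-u$ changes $c^*(e)$ into $-c^*(-e)$. By this and by approximation, we may assume $c>0$.

Take a smooth $f$ satisfying (H) with $\theta=1/2$, and fix the $\mathbb Z^N$-periodic conductivity of §5.3. Set

$$f_\delta(u)=f(u)+\delta u(1-u)(u-\tfrac12).$$

Its zeros are $0,1/2,1$. Its derivative is negative at $0$ and $1$, and positive at $1/2$.

We claim that for small $\delta>0$, every periodic steady state with values in $[0,1]$ is constant. Otherwise, take nonconstant ones $u_\delta$ with $\delta\to0$. Along a subsequence, they converge uniformly to a periodic steady state $u_0$ for $f$. Since $f\ge0$, integration over a cell gives $f(u_0)\equiv0$. So $u_0$ is a constant, and $f'(u_0)\le0$.

Hence $f_\delta'\le o(1)$ on the range of $u_\delta$. If $m_\delta$ is the mean of $u_\delta$, integration over a cell gives

$$\int a|\nabla u_\delta|^2=\int\big(f_\delta(u_\delta)-f_\delta(m_\delta)\big)(u_\delta-m_\delta)\le o(1)\int(u_\delta-m_\delta)^2 .$$

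This contradicts the Poincaré inequality and proves the claim.

For small $\delta$, fronts therefore exist by (F4). By (S) and Lemma 4, their speeds satisfy (14). Multiplying both $a$ and $f_\delta$ by $\Lambda$ multiplies the speeds by $\Lambda$, which finishes the proof. ∎

### Proof of Corollary 3

We may assume $\varepsilon<1$. Approximate $\mathcal K$ by a polytope $P$ with $0$ in its interior. Let $h_P$ be its support function. Let $\Sigma\subset\mathbb S^{N-1}$ be a union of closed caps around the facet normals, of total measure less than $\varepsilon$.

Choose a continuous $c\ge h_P$ that equals $h_P$ at the facet normals and exceeds $2\varepsilon^{-1}\max_P|x|$ outside $\Sigma$. Formula (3) applied to $c$ gives $P$. For any $\delta>0$, Theorem 1 provides a domain with $(1-\delta)c\le\lambda^{-1}c^*\le(1+\delta)c$. Hence

$$(1-\delta)P\subset\lambda^{-1}\mathcal W\subset(1+\delta)P.$$

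For small $\delta$, this proves items 1 and 2.

Fix $e\notin\Sigma$, and let $x\in\partial\mathcal W$ maximize $x\cdot e$. By (3), there are directions $\xi_n$ with $c^*(\xi_n)-x\cdot\xi_n\to0$. They eventually lie in $\Sigma$, by item 2. Any limit of them is an outer normal at $x$ different from $e$. This proves item 3.

For item 4, fix $\beta\in(\theta,1)$ and $\gamma$ with $\max w<\gamma<c^*(e)$. For large $t$, let

$$m(t)=\max\{x\cdot e:\ x\in\overline\Omega,\ u(t,x)\ge\beta\}.$$

By (F2), $m(t)-\gamma t\to-\infty$. So there are $t_n\to\infty$ such that $m(t_n+t)\le m(t_n)+\gamma t+1$ for all $t\ge0$. Let $k_n\in\mathbb Z^N$ be a lattice point nearest to a point attaining $m(t_n)$. Along a subsequence, $u(t_n+t,k_n+x)$ converges locally uniformly to an entire solution $u_\infty$. It satisfies $u_\infty(0,z)\ge\beta$ at some point $z$, and

$$u_\infty(t,x)\le\beta\qquad\text{for }t\ge0,\ x\cdot e\ge\gamma t+C.\tag{16}$$

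If $u_\infty(0,\cdot)$ were constant, it would equal $\beta$, and $u_\infty$ would then increase. This contradicts (16). If $u_\infty(0,\cdot)$ were a time slice of a pulsating front, $u_\infty$ would coincide with that front for $t\ge0$. By (16), the front would have direction $e$ and speed at most $\gamma<c^*(e)$, which is impossible. ∎
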